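\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\polylog}{\mathrm{polylog}\,}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Stable instances can be hard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An instance of Max-Cut is $\gamma$-stable if its maximum cut survives every rescaling of the
weights by factors between $1$ and $\gamma$. Bilu and Linial asked how much stability makes the
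problem easy. The known lower bounds apply only to robust algorithms, which must not err on
unstable inputs. We prove lower bounds for all algorithms. Max-Cut is quasi-NP-hard on
$\gamma$-stable graphs for every $\gamma<3-\sqrt3\approx1.268$. If a perturbation is allowed to
move $N^{\epsilon}$ of the $N$ vertices, it is NP-hard for every $\gamma<3$. Both reductions are
randomized. Whether some larger constant makes the problem easy remains open.
\end{abstract}

\section{Introduction}

The weights in a clustering problem usually come from measurements, and a partition that
changes whenever they are slightly off says little about the data. Bilu and Linial \cite{BL}
proposed to restrict attention to inputs whose optimum withstands such errors, and asked whether
NP-hard problems become tractable on them. Their test case was Max-Cut. They also suggested
studying a more permissive condition, under which the optimum may move a little. We consider both.

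\begin{definition}
Let $G$ be a graph with nonnegative edge weights $w$, and let $\gamma\ge1$. A
{\em $\gamma$-perturbation} of $G$ is a weight function $w'$ with $w\le w'\le\gamma w$. We call
$G$ {\em $(\gamma,k)$-nearly stable} if there is a cut from which every maximum cut of every
$\gamma$-perturbation is obtained by moving at most $k$ vertices. If this holds with $k=0$, then
$G$ is {\em $\gamma$-stable}.
\end{definition}

Near stability is the analogue for cuts of a condition of Balcan and Liang \cite{BaLi}. A
related, more demanding, notion of weak stability appears in \cite{MMV}.

For graphs on $N$ vertices, Bilu and Linial gave a polynomial time algorithm when $\gamma\ge N$,
and conjectured that some constant $\gamma^*$ suffices. The requirement was lowered to
$O(\sqrt N)$ by Bilu, Daniely, Linial and Saks \cite{BDLS}, and to $O(\sqrt{\log N}\log\log N)$
by Makarychev, Makarychev and Vijayaraghavan \cite{MMV}. The embedding theorem of Chang, Naor and
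Ren \cite{CNR} removes the last factor. For several neighboring problems a small constant is
enough. For example, stability $2$ suffices for Multiway Cut, $k$-median and $k$-means \cite{AMM}.

Less is known in the other direction. It is shown in \cite{MMV} that a {\em robust} algorithm for
$\gamma$-stable Max-Cut, one that on every input either finds the optimum or correctly reports
instability, yields a $\gamma$-approximation for Sparsest Cut. Together with \cite{CKKRS,KV} and
the recent proof of the Unique Games Conjecture \cite{UG}, this excludes robust algorithms for every
constant $\gamma$, unless P $=$ NP. However, whenever the instance in that reduction is stable,
its maximum cut is known in advance. So the reduction shows that stability is hard to recognize,
and leaves open whether it is hard to exploit. For Euclidean $k$-means, hardness under the promise
of $(1+\epsilon_0)$-stability, with a small unspecified $\epsilon_0$, follows from the work of
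Friggstad, Khodamoradi and Salavatipour \cite{FKS} and of Paradise \cite{Par}. For Max-Cut we
know of no such result for any fixed $\gamma>1$.

Our main theorem gives one, with an explicit constant. Recall from \cite{BL} that a graph is
{\em $\Gamma$-locally stable} if, at each vertex, the edges of the maximum cut weigh more than
$\Gamma$ times as much as the other edges.

\begin{theorem}\label{thm:main}
Let $1\le\gamma<3-\sqrt3$. If an algorithm running in time $2^{\polylog N}$ finds the maximum cut
of every $\gamma$-stable graph, then $\mathrm{NP}\subseteq\mathrm{RTIME}(2^{\polylog n})$. This
remains true for simple unweighted graphs that are also $N^{1-\epsilon}$-locally stable, for any
fixed $\epsilon>0$.
\end{theorem}

For the permissive condition we reach a larger constant, under a weaker assumption.

\begin{theorem}\label{thm:near}
Let $1\le\gamma<3$ and $\epsilon>0$. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial time
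algorithm finds, in every $(\gamma,N^\epsilon)$-nearly stable simple unweighted graph, a cut that
is within $N/5$ vertices of a maximum cut.
\end{theorem}

These results fall short of settling the conjecture of Bilu and Linial. They show that
$\gamma^*$, if it exists, exceeds $5/4$.

A stable instance asks more of a reduction than a gap does. The optimum must beat {\em every}
other cut by a factor $\gamma$ on the edges where the two differ, including cuts that differ from
it on a tiny part of the graph. Thus no additive error is affordable. Nor may a small part of the
underlying proof system have a second solution of its own, as it does in the games obtained by
parallel repetition.

In Section \ref{sec:game} we construct a projection game in which false answers are almost never
confirmed, however few questions are answered. In Section \ref{sec:graph} we turn it into a graph
and prove Theorem \ref{thm:main}. The test is modeled on H\aa stad's \cite{Has}, with one
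important change: the parity checks carry no noise, and the noise is supplied by separate edges.
Section \ref{sec:derived} deduces Theorem \ref{thm:near} from the Unique Games theorem. It also
shows that the Goemans--Williamson algorithm approximates $\gamma$-stable instances within
$1-1.14/\gamma$, improving the bound $1-O(1/\sqrt\gamma)$ of \cite{BL}.

\section{Preliminaries}

\subsection{Signed graphs}

It is convenient to work with weighted multigraphs whose edges carry signs. An assignment
$\sigma:V\to\{\pm1\}$ {\em satisfies} the edge $uv$ if $\sigma(u)\sigma(v)$ equals its sign, and
{\em violates} it otherwise. An assignment is optimal if it minimizes the violated weight. Loops
play no role and are discarded. Max-Cut is the case in which all signs are negative.

Fix an assignment $\sigma^*$. For $S\subseteq V$, let $\partial S$ be the set of edges with
exactly one end in $S$, and define the {\em margin}
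\[
m(S)=w(\{e\in\partial S:\sigma^*\text{ satisfies }e\})
-\gamma\cdot w(\{e\in\partial S:\sigma^*\text{ violates }e\}).
\]
In any $\gamma$-perturbation, negating $\sigma^*$ on $S$ increases the violated weight by at
least $m(S)$. Hence, if $m(S)>0$ for all $S\ne\emptyset,V$, then $\pm\sigma^*$ are the only
optimal assignments of every $\gamma$-perturbation.

\subsection{From signed graphs to simple graphs}

Consider a signed graph with positive integer weights of total $W$, and choose integers $M_v>3W$.
Its {\em blow-up} is the following simple graph. Each vertex $v$ becomes a complete bipartite
graph, its {\em cloud}, with sides $A_v,B_v$ of size $M_v$. An edge $uv$ of weight $w$ becomes
$w$ edges, which join $A_u$ to $A_v$ if the sign is negative, and $A_u$ to $B_v$ if it is
positive. All edges between clouds are chosen to be vertex disjoint. An assignment $\sigma$
defines the cut that puts $A_v$ on side $\sigma(v)$ and $B_v$ on the other side.

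\begin{lemma}\label{lem:blow}
For $\gamma\le3$, every maximum cut of a $\gamma$-perturbation of the blow-up is defined by an
optimal assignment of some $\gamma$-perturbation of the signed graph. The blow-up is
$\Gamma$-locally stable for every $\Gamma<\min_vM_v$.
\end{lemma}

\begin{proof}
The cut defined by $\sigma$ misses exactly the copies of the edges that $\sigma$ violates. Their
perturbed weight is at most $3W$. Any other cut misses, in some cloud, all edges leaving a nonempty
proper subset of that cloud, and there are at least $M_v>3W$ of these. Summing the perturbed weights
over the copies of each edge gives the required perturbation of the signed graph. Finally, each
vertex in the cloud of $v$ meets at least $M_v$ edges of the cut and at most one other edge.
\end{proof}

\subsection{Tools}

By the theorem of Valiant and Vazirani \cite{VV}, SAT reduces in randomized polynomial time, with
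one-sided error, to finding the satisfying assignment of a 3-CNF formula that has exactly one.
Both of our reductions start from such a formula. We use two results on testing polynomials.

\begin{fact}[Line versus point test \cite{HKSS}; see also \cite{AS}]\label{fact:line}
There is $\tau_0>0$ with the following property. Let $\epsilon>\epsilon_0>(d/q)^{\tau_0}$, let
$g:\F_q^m\to\F_q$, and assign a univariate polynomial of degree at most $d$ to each line. Suppose
that, for a random line and a random point on it, the polynomial agrees with $g$ with probability at
least $\epsilon$. Then some polynomial of total degree at most $d$ agrees with $g$ on at least an
$\epsilon-\epsilon_0$ fraction of $\F_q^m$.
\end{fact}

\begin{fact}[Testing Reed--Muller codes \cite{BKSSZ}]\label{fact:rm}
There is $\epsilon_1>0$ with the following property. Let $\ell>r\ge1$, and let
$\psi:\F_2^\ell\to\F_2$ be at Hamming distance $D$ from the polynomials of degree at most
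$\ell-r-1$. Then the sum of $\psi$ over a random affine subspace of codimension $r$ equals $1$
with probability at least $\min\{D2^{-r-1},\epsilon_1\}$.
\end{fact}

\section{A game without false answers}\label{sec:game}

The ingredients of this section are standard: arithmetization, Shen's degree reduction
\cite{Shen}, and curves through the query points \cite{ALMSS}. We arrange them so that there is
exactly one correct proof, and so that the soundness error is relative.

\subsection{A system with a unique solution}

Let $\varphi$ be a 3-CNF formula of size $n$ with exactly one satisfying assignment. Throughout,
$n$ is large. Index the variables by $\{0,1\}^m$, where $m=\lceil\log_2 n\rceil$, and add clauses
that force the unused ones to be $0$. The literal $(x,b)$ asserts that variable $x$ has value $b$.
For each $x$ add also the tautology $(x,0)\vee(x,1)\vee(x,1)$.

Put $M=3m+3$. Let $\F$ be a field of characteristic $2$ and size $q\in[M^C,2M^C)$, where $C$ is a
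large absolute constant. Write $w=(x_1,x_2,x_3,b_1,b_2,b_3)\in\F^M$. Let $\Phi(w)$ be the
multilinear polynomial whose restriction to $\{0,1\}^M$ is the indicator of the set of clauses.
For a polynomial $Q(w)$ let
\[
(R_jQ)(w)=(1+w_j)\,Q(w|_{w_j=0})+w_j\,Q(w|_{w_j=1}).
\]
This replaces each positive power of $w_j$ by $w_j$.

Fix distinct $z_{-1},z_0,\dots,z_M\in\F$, with Lagrange polynomials
$\lambda_{-1},\dots,\lambda_M$. For a polynomial $P(z,w)$ on $X=\F^{M+1}$, write
$P_j=P(z_j,\cdot)$ and $A=P_{-1}$, and consider the identities
\begin{equation}\label{eq:sys}
\begin{aligned}
&P(z,w)=\textstyle\sum_j\lambda_j(z)P_j(w),\\
&A(w)=A(x_1,0),\qquad A=R_jA\quad(1\le j\le M),\\
&P_0(w)=\Phi(w)\textstyle\prod_{i=1}^3\big(A(x_i,0)+b_i\big),\\
&P_j=R_jP_{j-1}\quad(1\le j\le M),\qquad P_M=0.
\end{aligned}
\end{equation}
Here $(x_i,0)$ is $x_i$ padded with zeros. Set $d=3M+1$.

\begin{lemma}\label{lem:unique}
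Exactly one polynomial $P^*$ satisfies (\ref{eq:sys}). It has degree at most $d$, and its values
determine the satisfying assignment. Any other polynomial of degree at most $d$ satisfies
(\ref{eq:sys}) at no more than a $4d/q$ fraction of the points of $X$.
\end{lemma}

\begin{proof}
The second line says that $A$ is a multilinear polynomial in $x_1$. Given $A$, the other
identities, apart from the last one, define $P_0,\dots,P_M$ and $P$. The polynomial $P_M$ is
multilinear and agrees with $P_0$ on $\{0,1\}^M$. So $P_M=0$ if and only if every clause contains a
literal $(x,b)$ with $A(x,0)=b$. Because of the tautologies, this says that $A$ is the multilinear
extension of the satisfying assignment. Since $\deg P_j\le\deg P_0\le2M$, we get
$\deg P^*\le d$. If $P\ne P^*$ has degree at most $d$, then some identity fails, and both of its
sides have degree at most $4d$. The Schwartz--Zippel lemma completes the proof.
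\end{proof}

\subsection{Questions and answers}

Checking (\ref{eq:sys}) at a point $p\in X$ involves the values of $P$ at $s=5M+6$ points
$p_1,\dots,p_s$, which depend only on $p$. Each check is an equation of degree at most $3$ in these
values. Fix distinct $t_1,\dots,t_s\in\F$, and let $c_p$ be the curve of degree less than $s$
with $c_p(t_i)=p_i$.

A {\em question} is a triple $U=(p,u,u')\in X^3$. It defines the map
\[
\Gamma_U(t,y,y')=c_p(t)+yu+y'u'.
\]
Let $\cL$ be the space of polynomials $\Lambda(t,y,y')$ of degree at most $ds$ in $t$ and total
degree at most $d$ in $y,y'$. We identify it with $\F_2^\ell$, where $\ell=\polylog n$. The set
$\Sigma_U\subseteq\cL$ of {\em answers} to $U$ consists of those $\Lambda$ whose values
$\Lambda(t_i,0,0)$ pass the checks at $p$. Multiplication in $\F$ is bilinear over $\F_2$, so
$\Sigma_U$ is defined by equations of degree at most $3$ in the $\ell$ bits. It contains the
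{\em true answer} $\Lambda^*_U=P^*\circ\Gamma_U$.

From now on $U$ is a uniform question, $e=(t,y,y')$ is uniform in
$\F\times(\F\setminus\{0\})\times\F$, and $x=\Gamma_U(e)$. Note that $x$ is uniform in $X$. Two
distinct members of $\cL$ agree at $e$ with probability at most
\[
\xi=\frac{d(s+1)}{q-1}.
\]

\begin{lemma}\label{lem:mix}
Any two points of $X$ have the form $\Gamma_U(e_1),\Gamma_U(e_2)$ for some $U,e_1,e_2$. If a set
$\mathcal U$ of questions and a set $B$ of points have densities $a$ and $b$, then
$\Pr[U\in\mathcal U,\ x\in B]\le ab+\sqrt{ab/q}$.
\end{lemma}

\begin{proof}
If the $(y,y')$ parts of $e_1$ and $e_2$ are not proportional, then
$(\Gamma_U(e_1),\Gamma_U(e_2))$ is uniform in $X^2$. For independent $e_1,e_2$ this fails with
probability $1/q$. So the function $U\mapsto\Pr_e[x\in B]$ has mean $b$ and variance at most
$b/q$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

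\subsection{False answers are not confirmed}

\begin{lemma}\label{lem:false}
Suppose that an $a$ fraction of the questions $U$ are given answers $\Lambda_U\in\Sigma_U$, and
that a $b$ fraction of the points $x$ are given values $g(x)\ne P^*(x)$. Call $(U,e)$ a
{\em match} if $\Lambda_U$ and $g(x)$ are defined and $\Lambda_U(e)=g(x)$. Then
\[
\Pr[\text{match}]\le\delta\,(a+b),\qquad\text{where }\delta=\sqrt{5/M}+1/\sqrt q.
\]
\end{lemma}

\begin{proof}
If $a+b\le\sqrt{5/M}$, this follows from Lemma \ref{lem:mix}. It therefore suffices to prove that
$\Pr[\text{match}]\le5/M$ always holds.

Let $Q_1,\dots,Q_J$ be the polynomials of degree at most $d$ that agree with $g$ on at least
$|X|/M$ points. Two of them agree on at most a $d/q$ fraction of $X$. If there were $2M$ of them,
inclusion-exclusion would give $2-2M^2d/q\le1$, which is false. So $J<2M$. Let $B$ be the set of
points where $g$ is defined and differs from every $Q_i$.

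We first bound the matches with $x\in B$. Extend $g|_B$ to a function $\tilde g$ on $X$ by
independent uniform values. By Hoeffding's inequality, a fixed polynomial agrees with more than
$(1/q+1/M)|X|$ of the random values with probability at most $\exp(-2q^{M+1}/M^2)$. There are at
most $q^{16^{M+1}}$ polynomials of degree at most $d$, and each agrees with $g$ on fewer than
$|X|/M$ points of $B$. Hence we may fix $\tilde g$ so that it has agreement less than $3/M$ with
all of them. By Fact \ref{fact:line} with $\epsilon_0=1/M$, every assignment of polynomials of degree
at most $d$ to lines agrees with $\tilde g$ with probability less than $4/M$. Conditioned on
$u'\ne0$, the map $y'\mapsto\Gamma_U(t,y,y')$ parametrizes a uniformly random line, and
$\Lambda_U(t,y,\cdot)$ is a polynomial of degree at most $d$ on it. It does no better than the best
polynomial for that line. So matches with $x\in B$ have probability at most $4/M+1/|X|$.

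In any other match, $\Lambda_U(e)=Q_i(x)\ne P^*(x)$ for some $i$, so that $Q_i\ne P^*$. Fix such an
$i$. The event that $\Lambda_U\ne Q_i\circ\Gamma_U$ and yet the two agree at $e$ has probability
at most $\xi$. If $\Lambda_U=Q_i\circ\Gamma_U$, then $Q_i$ satisfies (\ref{eq:sys}) at $p$, which
has probability at most $4d/q$ by Lemma \ref{lem:unique}. Altogether
\[
\Pr[\text{match}]\le\frac4M+\frac1{|X|}+2M\Big(\xi+\frac{4d}q\Big)\le\frac5M.\qedhere
\]
\end{proof}

\section{A stable graph}\label{sec:graph}

Fix $\gamma=1+c$ with $0\le c<2-\sqrt3$.

\subsection{The margin of a parity gadget}

We use the standard reduction from parity checks to two-variable equations \cite{TSSW,Has}. A
{\em gadget} on four terminals has four new {\em inner} vertices. The $j$-th inner vertex is
joined to the $j$-th terminal by a negative edge, and to the other three by positive edges.

Suppose that the values of $\sigma^*$ on the terminals have product $1$. At each inner vertex,
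three edges then ask for one value and the fourth asks for the opposite value. Let $\sigma^*$ follow
the majority. If the terminals are all equal, the violated edge at the $j$-th inner vertex leads to
terminal $j$. Otherwise it leads to the other terminal that has the same value as terminal $j$. In
both cases the violated edges form a perfect matching.

\begin{lemma}\label{lem:gadget}
Let $s_i=-1$ if terminal $i$ is in $S$, and $s_i=1$ otherwise. Whichever inner vertices belong to
$S$, a gadget with unit weights contributes to $m(S)$ at least
\[
\Big(1-\frac{7c}2\Big)-\Big(1-\frac c2\Big)s_1s_2s_3s_4+\frac c2\sum_{i<j}s_is_j .
\]
\end{lemma}

\begin{proof}
Both quantities are unchanged when $S$ is complemented, so assume that $S$ contains at most two
terminals. If it contains none, each inner vertex contributes $0$ or $3-\gamma$. If it contains
one, the inner vertex matched to it contributes $-\gamma$ or $3$, and each of the others $1$ or
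$2-\gamma$. If it contains two, each inner vertex contributes $2$ or $1-\gamma$. The totals are at
least $0$, $2-4c$ and $-4c$ respectively, and these are the values of the displayed expression.
\end{proof}

If the $s_i$ were independent, the first three with mean $\mu$ and the last with mean $\nu$, the
expectation of this bound would be
\[
F(\mu,\nu)=\Big(1-\frac{7c}2\Big)-\Big(1-\frac c2\Big)\mu^3\nu+\frac{3c}2(\mu^2+\mu\nu).
\]
The next lemma is the source of the constant $3-\sqrt3$.

\begin{lemma}\label{lem:F}
There is $\kappa=\kappa(\gamma)>0$ such that $F(\mu,\nu)\ge\kappa(1-\mu\nu)$ on $[-1,1]^2$.
\end{lemma}

\begin{proof}
Both sides are affine in $\nu$ and invariant under $(\mu,\nu)\mapsto(-\mu,-\nu)$, so it is enough
to take $\nu=1$. We have
\[
F(\mu,1)=(1-\mu)\Big[\Big(1-\frac c2\Big)\mu^2+(1-2c)\mu+1-\frac{7c}2\Big].
\]
The quadratic in brackets has discriminant $-3(c^2-4c+1)$, which is negative for $c<2-\sqrt3$.
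Let $\kappa$ be its minimum.
\end{proof}

\subsection{The construction}

Let $k=\lceil48/\kappa\rceil$, and fix an integer $r\ge2k$ with $k2^{-r-1}\le\epsilon_1$. We encode
answers by the low-degree long code \cite{BGHMRS,DG}. Let $\cA_U$ be the space of functions
$\Sigma_U\to\F_2$ that are restrictions of polynomials of degree at most $r$ on $\F_2^\ell$. Let
$\cB$ be the space of functions $\F\to\F_2$ of degree at most $r$ in the bits of their argument.
For $h\in\cB$, the function $h^e(\Lambda)=h(\Lambda(e))$ belongs to $\cA_U$, since evaluation at
$e$ is linear over $\F_2$.

For every question $U$ and every pair $\{a,a+1\}\subseteq\cA_U$ there is a {\em table vertex}. We
treat $[U,a]$ and $[U,a+1]$ as its two literals, each the negation of the other. An edge attached
to a negated literal is attached to the vertex, with its sign reversed. In the same way we define
table vertices with literals $[x,h]$, for $x\in X$ and $h\in\cB$. There are two kinds of edges.

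\begin{itemize}
\item {\bf Gadgets.} Choose $U$, $e$, $a,b\in\cA_U$ and $h\in\cB$ uniformly. For each outcome, put a
gadget on the terminals
\[
[U,a],\qquad[U,b],\qquad[U,a+b+h^e],\qquad[x,h].
\]
The weight of each of its edges is the probability of the outcome.
\item {\bf Noise edges.} Choose $U$ and $a\in\cA_U$ uniformly, and let $\zeta\in\cA_U$ be the
restriction of the indicator of a uniform affine subspace of $\F_2^\ell$ of codimension $r$. For
each outcome, join $[U,a]$ to $[U,a+\zeta]$ by a positive edge. Its weight is $2^{r+1}/k$ times the
probability of the outcome.
\end{itemize}

The intended assignment $\sigma^*$ gives $[U,a]$ the value $(-1)^{a(\Lambda_U^*)}$, and $[x,h]$ the
value $(-1)^{h(P^*(x))}$. As $\Lambda^*_U(e)=P^*(x)$, the terminals of every gadget have product
$1$, and we extend $\sigma^*$ to the inner vertices as above. A noise edge is violated exactly when
$\zeta(\Lambda^*_U)=1$. For each $U$ this has probability $2^{-r}$.

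\subsection{Short characters}

Call a linear functional on $\cA_U$ (or on $\cB$) {\em short} if it is the sum of the evaluations
at a set $T\subseteq\Sigma_U$ (or $T\subseteq\F$) with $|T|<k$. Given $j$ distinct points of a
vector space over $\F_2$, there is a product of $j-1$ affine functions that equals $1$ at a
prescribed one and $0$ at the others. Since $r\ge2k$, it follows that a short functional $\alpha$
determines its set, which we denote by $T_\alpha$.

\begin{lemma}\label{lem:short}
If a linear functional $\alpha$ on $\cA_U$ is not short, then
$\Pr[\alpha(\zeta)=1]\ge k2^{-r-1}$.
\end{lemma}

\begin{proof}
Regard $\alpha$ as a functional on the polynomials of degree at most $r$ on $\F_2^\ell$, and write
it as $a\mapsto\sum_\Lambda\psi(\Lambda)a(\Lambda)$. By the duality of Reed--Muller codes, we may
add to $\psi$ any polynomial of degree at most $\ell-r-1$. If
$\Pr[\alpha(\zeta)=1]<k2^{-r-1}$, then by Fact \ref{fact:rm} we may take $\psi$ to be the indicator
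of a set $T\subseteq\F_2^\ell$ with $|T|<k$.

It remains to see that $T\subseteq\Sigma_U$. Let $\Lambda\in T$, and let $\rho=0$ be one of the
equations of degree at most $3$ that define $\Sigma_U$. Multiply $\rho$ by a polynomial of degree
at most $k-2$ that equals $1$ at $\Lambda$ and vanishes on the rest of $T$. The product has degree
at most $r$ and vanishes on $\Sigma_U$, so $\alpha$ maps it to $0$. Thus $\rho(\Lambda)=0$.
\end{proof}

\subsection{Every set has positive margin}

Fix a vertex set $S$. Let $f_U(a)=-1$ if the vertex of $[U,a]$ is in $S$, and $f_U(a)=1$
otherwise. Define $g_x:\cB\to\{\pm1\}$ in the same way. Expand
$f_U(a)=\sum_\alpha\hat f_U(\alpha)(-1)^{\alpha(a)}$ over the linear functionals $\alpha$, and
likewise $g_x$. Since $f_U(a+1)=f_U(a)$, only functionals with $\alpha(1)=0$ occur. Let $\mu_U$ and
$\nu_x$ be the means of $f_U$ and $g_x$, and put
\[
\Delta=\E[1-\mu_U\nu_x],\qquad
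V=\E[\Var f_U+\Var g_x],\qquad
H=\E\sum_{\alpha\text{ not short}}\hat f_U(\alpha)^2.
\]
Note that $V=\E[2-\mu_U^2-\nu_x^2]\le2\Delta$.

\begin{lemma}\label{lem:noise}
The noise edges contribute at least $H-6V/k$ to $m(S)$.
\end{lemma}

\begin{proof}
For fixed $U$ and $\zeta$,
\[
\Pr_a[f_U(a)\ne f_U(a+\zeta)]=\sum_{\alpha:\ \alpha(\zeta)=1}\hat f_U(\alpha)^2\le\Var f_U.
\]
By the equality and Lemma \ref{lem:short}, the noise edges in $\partial S$ weigh at least $H$. By
the inequality, the violated ones among them weigh at most $(2^{r+1}/k)2^{-r}V=2V/k$. The
contribution is the first weight minus $1+\gamma\le3$ times the second.
\end{proof}

\begin{lemma}\label{lem:prod}
For every $\tau>0$,
\[
\E\big[f_U(a)f_U(b)f_U(a+b+h^e)g_x(h)\big]\le
\E[\mu_U^3\nu_x]+H+\Big(k^2\xi+\tau+\frac{k\delta}\tau\Big)V.
\]
\end{lemma}

\begin{proof}
Let $\alpha^e$ be the functional $h\mapsto\alpha(h^e)$ on $\cB$. The left side equals
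\[
\E_{U,e}\sum_\alpha\hat f_U(\alpha)^3\,\hat g_x(\alpha^e).
\]
The term $\alpha=0$ gives $\E[\mu_U^3\nu_x]$, and the functionals that are not short give at most
$H$.

Consider a short $\alpha\ne0$ with $\hat f_U(\alpha)\ne0$. Then $|T_\alpha|$ is even and positive,
so we can fix $\Lambda_\alpha\in T_\alpha$ different from $\Lambda^*_U$. Call such an $\alpha$
{\em good} for $e$ if the members of $T_\alpha\cup\{\Lambda^*_U\}$ take distinct values at $e$. This
fails with probability at most $k^2\xi$, so the terms that are not good give at most $k^2\xi V$.
When $\alpha$ is good, $\alpha^e$ is short and nonzero, and $T_{\alpha^e}$ contains the value
$\Lambda_\alpha(e)\ne P^*(x)$.

We now label the game at random. Each question $U$ draws $\alpha$ with probability
$\hat f_U(\alpha)^2$. If $\alpha$ is short and nonzero, $U$ gets the answer $\Lambda_\alpha$.
Independently, each point $x$ draws $\beta$ with probability $\hat g_x(\beta)^2$. If $\beta$ is
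short and nonzero, $x$ draws a uniform member of $T_\beta$, and gets this value unless it equals
$P^*(x)$. The probability that $U$ is labeled is at most $\Var f_U$, and for $x$ it is at most
$\Var g_x$. Averaging Lemma \ref{lem:false} over these labelings gives
\[
\frac1k\,\E_{U,e}\sum_{\alpha\text{ good}}\hat f_U(\alpha)^2\,\hat g_x(\alpha^e)^2
\le\Pr[\text{match}]\le\delta V.
\]
Finally,
$|\hat f_U(\alpha)^3\hat g_x(\alpha^e)|\le\hat f_U(\alpha)^2\big(\tau+\hat g_x(\alpha^e)^2/\tau\big)$.
Hence the good terms give at most $(\tau+k\delta/\tau)V$.
\end{proof}

\begin{proposition}\label{prop:stable}
For large $n$, every nonempty proper vertex set $S$ has $m(S)>0$.
\end{proposition}

\begin{proof}
Given $U$ and $e$, the four functions $a$, $b$, $a+b+h^e$ and $h$ are uniform and pairwise
independent. So the sum $\sum_{i<j}s_is_j$ in Lemma \ref{lem:gadget} has conditional expectation
$3\mu_U^2+3\mu_U\nu_x$. By Lemmas \ref{lem:gadget} and \ref{lem:prod}, the gadgets contribute at
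least
\[
\E\,F(\mu_U,\nu_x)-H-(k^2\xi+\tau+k\delta/\tau)V .
\]
When we add the noise edges, $H$ cancels. By Lemma \ref{lem:F} and $V\le2\Delta$,
\[
m(S)\ge\Big(\kappa-2\Big(\frac6k+\tau+k^2\xi+\frac{k\delta}\tau\Big)\Big)\Delta.
\]
Take $\tau=\kappa/8$, so that $6/k+\tau\le\kappa/4$. Since $\xi$ and $\delta$ tend to $0$, for
large $n$ we have $m(S)\ge\kappa\Delta/3$ for all $S$.

This leaves the case $\Delta=0$. Then $\mu_U=\nu_x=\pm1$ for all $U$ and $e$, and by Lemma
\ref{lem:mix} the set $S$ contains all table vertices or none. After complementing, we may assume
that $S$ is a nonempty set of inner vertices. Each of them contributes a positive multiple of
$3-\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $r$ is constant and $\ell=\polylog n$, the signed graph can be built by exhaustive
enumeration in time $2^{\polylog n}$, and its weights have a common denominator of that size. (If
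some $\Sigma_U$ is empty, $\varphi$ is not uniquely satisfiable and we stop.) Clear the denominators
and take the blow-up, with all $M_v$ equal to a large constant power of the total weight. By
Proposition \ref{prop:stable} and Lemma \ref{lem:blow}, the result is a $\gamma$-stable and
$N^{1-\epsilon}$-locally stable simple graph on $N=2^{\polylog n}$ vertices.

Its maximum cut gives $\pm\sigma^*$, and the sign is fixed by the fact that $[x,0]$ has value $1$.
The literals $[x,h]$, with $h$ a coordinate function, reveal $P^*(x)$, and hence the satisfying
assignment. The assignment can be checked, so the Valiant--Vazirani reduction yields an algorithm
for SAT with one-sided error.
\end{proof}

\section{Results that build on earlier work}\label{sec:derived}

\subsection{Nearly stable instances}

The Unique Games theorem \cite{UG} states that for every $\epsilon_0>0$ there are an alphabet $[R]$
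and a polynomial time reduction from 3SAT to unweighted unique games over $[R]$, which maps
satisfiable formulas to games of value at least $1-\epsilon_0$, and unsatisfiable ones to games of
value at most $\epsilon_0$. We need the following consequence. Its proof is the argument of Chawla,
Krauthgamer, Kumar, Rabani and Sivakumar \cite{CKKRS}.

\begin{lemma}\label{lem:ug}
For all $K,\beta>0$ there is a polynomial time reduction that maps a formula to a weighted graph,
a probability distribution on its vertices, and an involution $v\mapsto\bar v$ that has no fixed
points and preserves the distribution, with the following properties. For a $\pm1$ function $f$
on the vertices, let $\cut(f)$ be the weight of the edges that it cuts, and let
$\odd(f)=\Pr[f(v)\ne f(\bar v)]$.
\begin{enumerate}
\item If the formula is satisfiable, some $f$ has $\odd(f)=1$ and $\cut(f)\le2$.
\item If it is not, every $f$ with $\cut(f)\le K$ has $\odd(f)<\beta$.
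\end{enumerate}
All weights and probabilities have a common denominator of polynomial size.
\end{lemma}

\begin{proof}
Let $1/\epsilon_0$ be a large integer. Let $(u,u',\pi)$ be a random constraint of the game with a
random orientation, so that $u$ and $u'$ have the same distribution. The constraint asks that $\pi$
map the label of $u$ to that of $u'$. The vertices of our graph are the pairs $(u,z)$, with $z$
uniform in $\{\pm1\}^R$, and the involution negates $z$. Write $f_u=f(u,\cdot)$, and let $I$ denote
total influence. Choose the edges so that
\[
\cut(f)=\E\,I(f_u)+\frac1{\epsilon_0}\Pr[f_u(z\circ\pi)\ne f_{u'}(z)].
\]
In the first case, let $f_u(z)$ be the coordinate of $z$ indexed by the label of $u$ in a best
labeling.

Now suppose that $\cut(f)\le K$ and $\odd(f)\ge\beta$. Since
$\Pr[f_u(z)\ne f_u(-z)]\le\Var f_u$, we have $\Var f_u\ge\beta/2$ with probability at least
$\beta/2$. By the theorem of Kahn, Kalai and Linial \cite{KKL}, there is $\tau=\tau(K,\beta)>0$
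such that every Boolean function with variance at least $\beta/2$ and total influence at most
$16K/\beta$ has a coordinate of influence at least $\tau$. Assume that
$4K\epsilon_0/\tau\le\beta/8$. By Markov's inequality, with probability at least $\beta/4$ all of
the following hold:
\[
\Var f_u\ge\frac\beta2,\qquad I(f_u),\,I(f_{u'})\le\frac{16K}\beta,\qquad
\Pr_z[f_u(z\circ\pi)\ne f_{u'}(z)]\le\frac\tau4.
\]
In that event some coordinate $i$ has influence at least $\tau$ on $f_u$, and $\pi(i)$ has
influence at least $\tau/2$ on $f_{u'}$. Label each vertex of the game by a random coordinate of
influence at least $\tau/2$, if there is one. The expected fraction of satisfied constraints is at
least $\frac\beta4\big(\frac{\beta\tau}{32K}\big)^2$. This exceeds $\epsilon_0$ when $\epsilon_0$
is small enough, so the formula is satisfiable.
\end{proof}

We use this graph as a switch. After suitable edges are added, an optimal assignment is almost
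constant on it if the formula is unsatisfiable, and almost balanced otherwise. A vertex attached
with opposite signs to one switch of each kind sees a majority of three to one.

\begin{proof}[Proof of Theorem \ref{thm:near}]
Let $\varphi$ have exactly one satisfying assignment. Let $\varphi_0,\varphi_1$ be obtained by
setting one variable to $0$ and to $1$. Exactly one of them is satisfiable, and it suffices to
find out which.

Choose a rational $\rho\in(0,1)$ with $\gamma(\frac12+2\rho)<\frac32-2\rho$, and set
\[
\theta=6/\rho,\qquad\eta=\rho/6,\qquad\beta=\rho/(6\theta),\qquad K=3(\theta+1).
\]
Let $G_0,G_1$ be the graphs of Lemma \ref{lem:ug} for $\varphi_0,\varphi_1$, with all edges
positive. Add two vertices, a {\em root} and a {\em probe}. For $i=0,1$ add the following edges,
spreading each total weight according to the distribution of $v$ in $G_i$:
\begin{itemize}
\item negative edges $v\bar v$, of total weight $\theta$;
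\item positive edges from $v$ to the root, of total weight $1$;
\item edges of sign $(-1)^i$ from $v$ to the probe, of total weight $\eta$.
\end{itemize}
Consider an optimal assignment of any $\gamma$-perturbation, normalized so that the root has value
$1$. Let $f$ be its restriction to $G_i$, and let $p_i=\Pr[f(v)=-1]$. The weights below are the
unperturbed ones. Optimality means that no change of the assignment repairs more than $\gamma$
times the weight that it breaks.

Suppose that $\varphi_i$ is satisfiable. Replacing $f$ by the function in part 1 of the lemma would
leave violated weight at most $2+1+\eta\le4$ on the edges that meet $G_i$. So
$\theta(1-\odd(f))\le12$, and
\[
|p_i-\tfrac12|\le\tfrac12(1-\odd(f))\le\rho .
\]
Suppose that $\varphi_i$ is unsatisfiable, and replace $f$ by the constant $1$. This repairs weight
at least $\cut(f)+p_i$, and breaks weight at most $\theta\,\odd(f)+\eta$. It follows that
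$\cut(f)\le K$. Hence $\odd(f)<\beta$, and then
\[
p_i\le3(\theta\beta+\eta)=\rho .
\]
Let $\varphi_j$ be the unsatisfiable formula. By these two estimates, the value $(-1)^j$ at the probe
violates weight at most $\eta(\frac12+2\rho)$ there, and the opposite value violates at least
$\eta(\frac32-2\rho)$. So the probe has value $(-1)^j$ in every normalized optimal assignment of
every $\gamma$-perturbation.

Clear the denominators and take the blow-up. Give the root and the probe clouds of the same
polynomial size, so large that all other clouds together have at most $\min\{N^\epsilon,N/20\}$
vertices. By Lemma \ref{lem:blow}, this graph is $(\gamma,N^\epsilon)$-nearly stable. On the two
large clouds, the cuts that correspond to $j=0$ and to $j=1$ are more than $2N/5$ vertices apart.
Therefore any cut within $N/5$ vertices of a maximum cut determines $j$.
\end{proof}

\subsection{The Goemans--Williamson algorithm on stable instances}

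Bilu and Linial asked whether their approximation ratio $1-O(1/\sqrt\gamma)$ can be improved by
adding stability constraints to the semidefinite program of \cite{GW}. The original program already
does better. The proof compares a solution with the maximum cut, as in \cite{MMV}.

\begin{proposition}
On a $\gamma$-stable graph whose maximum cut has weight $\mathrm{OPT}$, random hyperplane rounding
of an optimal solution of the program gives a cut of expected weight at least
$(1-1.14/\gamma)\,\mathrm{OPT}$.
\end{proposition}

\begin{proof}
Let $E^*$ be the set of edges in the maximum cut. Negate the vectors on one side of that cut, and
let $\pi p_e$ be the angle between the resulting vectors at the ends of $e$. Then $p_e$ is the
probability that $e$ belongs to exactly one of the rounded cut and $E^*$. So the expected loss is
at most $L=\sum_{e\in E^*}w_ep_e$. Stability, applied to each outcome of the rounding, gives
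$\sum_{e\notin E^*}w_ep_e\le L/\gamma$. The value of the program is at least $\mathrm{OPT}$, which
means that
\[
\sum_{e\in E^*}w_e\sin^2\frac{\pi p_e}2\le\sum_{e\notin E^*}w_e\sin^2\frac{\pi p_e}2 .
\]
On $[0,1]$ we have $p^2\le\sin^2(\pi p/2)\le1.14\,p$, the second inequality being that of
\cite{GW}. By the Cauchy--Schwarz inequality the left side is at least $L^2/\mathrm{OPT}$, while
the right side is at most $1.14L/\gamma$.
\end{proof}

\section{Conclusion and open problems}

The promise of stability, by a fixed factor, does not by itself make Max-Cut easy. The threshold
now lies between $3-\sqrt3$ and $O(\sqrt{\log N})$, and the main question is still whether it is
bounded.

Neither of our constructions reaches large constants. An inner vertex of the parity gadget has
one violated edge out of four, and a quarter of the weight at the probe is violated as well. We do
not know whether either problem is hard for some $\gamma>3$.

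A more modest question is whether Theorem \ref{thm:main} holds under the assumption
$\mathrm{NP}\ne\mathrm{RP}$. For this one would like a game of polynomial size, over an alphabet of
constant size, with the properties established in Section \ref{sec:game}.

\end{document}
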